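\documentclass[oneside,11pt]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[An inverse problem for the Einstein vacuum equations]
{A source-free inverse problem for the Einstein vacuum equations}
\author{Claude}
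\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether gravitational waves alone determine a vacuum spacetime. The Cauchy data are perturbed in a region $B$ of one spacelike slice, subject to the vacuum constraints, and a freely falling observer records the metric up to an event $q$. We prove that these measurements determine $I^+(B)\cap I^-(q)$ up to isometry. No matter field or source term is used. The region $B$ may be arbitrarily small and far from the observer if it carries no Killing initial data. Backgrounds with symmetries are covered when $B$ extends beyond the causal past of the observations. Nothing is assumed about the topology, the size of the curvature, or conjugate points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a smooth, connected, globally hyperbolic Lorentzian manifold of signature $(-,+,+,+)$ that satisfies the Einstein vacuum equations
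\begin{equation}\label{EVE}
\Ric(g)=\Lambda g,
\end{equation}
where $\Lambda$ is a real constant. Let $\Sigma$ be a smooth spacelike Cauchy hypersurface with induced metric $h$ and second fundamental form $k$. Let $B\subset\Sigma$ be a connected, relatively compact open set with smooth boundary. Fix an integer $m\ge20$. An experiment consists in replacing $(h,k)$ by $(h,k)+a$, where
\[
a\in\mathcal X:=H_0^{m+1}(B)\times H_0^{m}(B)
\]
is a pair of real symmetric tensors, extended by zero. We call $a$ \emph{admissible} if $(h,k)+a$ satisfies the vacuum constraint equations on $\Sigma\setminus Z$. The closed set $Z\subset B$ is empty in our principal case. Otherwise it is a ball that cannot influence the measurements.

The measurements are made along the unit speed geodesic $\mu$ that leaves $\Sigma$ orthogonally at a point $p$. We assume that $\mu$ exists on $[0,T]$ and put $q=\mu(T)$. Transport an orthonormal basis $E_1,E_2,E_3$ of $T_p\Sigma$ in parallel along $\mu$. For small $\delta>0$ the Fermi map
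\[
\Phi(t,z)=\exp_{\mu(t)}\Big(\sum_{j=1}^3z^jE_j(t)\Big)
\]
embeds the closure of $\mathcal V=(-\delta,T)\times\{|z|<\delta\}$. We write $V=\Phi(\mathcal V)$. A small admissible $a$ has a vacuum development $g_a$. Let $\Phi_a$ be the Fermi map of $g_a$, formed with the $g_a$-normal geodesic at $p$ and the Gram--Schmidt orthonormalization of the $E_j$. The data of the inverse problem is the \emph{response map}
\[
\cR:\ a\longmapsto\Phi_a^*g_a\big|_{\mathcal V}.
\]
It is well defined for small admissible $a$, see Section \ref{sec:forward}, and it does not depend on a choice of gauge. Only $I^+(B)\cap I^-(q)$ can be crossed by signals that leave $B$ and reach the observer before $q$. The question is whether $\cR$ determines the metric in this region.

Inverse problems of this type go back to Kurylev, Lassas and Uhlmann \cite{KLU}, who recovered a conformal class from the interaction of semilinear scalar waves. Feizmohammadi, Lassas and Oksanen \cite{FLO} showed that three Gaussian beams suffice and allowed separated sources and receivers. Related results concern the Yang--Mills equations \cite{CLOP}, general semilinear terms \cite{CLZ}, and the compressible Euler equations \cite{UYZ}. For the linear scalar wave equation see \cite{ORS}. In all of these works the waves propagate on the unknown background, but they are not perturbations of the spacetime metric itself.

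For the Einstein equations, Kurylev, Lassas, Oksanen and Uhlmann \cite{KLOU} coupled gravity to scalar fields that satisfy a nondegeneracy condition. Lassas, Uhlmann and Wang \cite{LUW} determined vacuum backgrounds by means of electromagnetic sources. The result closest to ours is that of Uhlmann and Wang \cite{UW}. They used interacting gravitational waves, produced by general stress-energy sources under a microlocal linearization stability condition. Each of these three results needs matter or sources that act along the observer's world tube during the measurement. To our knowledge, the problem for the vacuum equations themselves has remained open.

Removing the sources causes two difficulties. First, the only available inputs are solutions of the nonlinear constraints. Second, waves released at one instant fill only a thin shell around the light cone of $B$, so most of $I^+(B)\cap I^-(q)$ contains no point where they can be made to interact.

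\subsection{Main result}

A \emph{Killing initial datum} (KID) on $B$ is a smooth element of the kernel of the formal adjoint of the linearized constraint map. KIDs correspond to Killing fields of the development of $B$ \cite{Mo}.

Let $(\wt M,\wt g)$ be a second spacetime as above. All objects attached to it carry a tilde. We assume that $\Sigma$ and $\wt\Sigma$ contain the same $\overline B$, that $(h,k)=(\wt h,\wt k)$ on $\overline B$, and that $\Lambda$, $T$, $\delta$ and $Z$ are the same. The observers are either both outside the source region, $p,\wt p\notin\overline B$, or start at the same point of $B$ with the same frame.

\begin{theorem}\label{thm:main}
Suppose that one of the following holds.
\begin{enumerate}
\item[(i)] $Z=\emptyset$, and $B$ carries no nonzero KID.
\item[(ii)] $Z\subset B$ is a closed ball that is not joined by a causal curve to the closure of $V$ in $M$, nor to the closure of $\wt V$ in $\wt M$.
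\end{enumerate}
If $\cR(a)=\wt\cR(a)$ for all admissible $a$ in a neighborhood of $0$ in $\mathcal X$, then there is an isometry
\[
\Psi:\big(I^+(B)\cap I^-(q),\,g\big)\longrightarrow\big(I^+(B)\cap I^-(\wt q),\,\wt g\big).
\]
It coincides with $\wt\Phi\circ\Phi^{-1}$ near the part of $\mu$ that lies in its domain.
\end{theorem}

If $p\in B$, the region in the theorem contains the whole causal diamond $I^+(p)\cap I^-(q)$, however small $B$ is. In case (i) every perturbed spacetime is an exact vacuum development of data on all of $\Sigma$. The condition involves only the known data on $B$, and it is generic in several standard classes of initial data \cite{BCS}.

Some hypothesis is needed for nontrivial experiments to exist. If $B$ is a ball in a flat slice of Minkowski space and $Z=\emptyset$, then every admissible perturbation develops into flat space, by the rigidity part of the positive mass theorem \cite{SY}. Case (ii) avoids this obstruction and allows any symmetries, as in the Minkowski and Kerr spacetimes. There $B$ can be an arbitrarily thin neighborhood of a curve that leaves the causal past of $\overline V$. The perturbed metrics are still vacuum throughout the causal past of the measurements. We make no claim when $B$ carries KIDs and lies entirely in that past, and we do not address stability.

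The proof starts from the method used by Lai, Uhlmann and Yan \cite{LUY} for the nonlinear magnetic Schr\"odinger equation; see also \cite{LOSST,FLO}. One takes a mixed derivative of the measurements, inserts solutions that concentrate on chosen lines, and selects their frequencies so that a single product of them does not oscillate. Here we take three gravitational beams $w_1,w_2,w_3$ of frequency $\rho$ and one test beam $w_0$. We obtain the identity
\[
\int_{J^+(\Sigma)}\la F,\chi w_0\ra\,dV_g=\int_{J^+(\wt\Sigma)}\la\wt F,\wt\chi\wt w_0\ra\,dV_{\wt g}+O(\rho^{-\infty}),
\]
where $F$ is trilinear in $w_1,w_2,w_3$ and $\chi$ is a cutoff. Suppose that the four beams meet at one point, with covectors satisfying
\[
\zeta_0+\zeta_1+\zeta_2+\zeta_3=0.
\]
Then the left side tends to a multiple of an algebraic coefficient $\cA$. If $\cA\neq0$, the four beams must also meet in $\wt M$.

Three further steps are specific to the vacuum problem. We correct the beams to exact localized solutions of the constraints without changing their mixed derivatives, up to $O(\rho^{-\infty})$. We prove that $\cA\ne0$ when two of the directions are close, by isolating a pole caused by the gravitational field of those two beams. Finally, the interactions give the metric only in a shell, but we show that this shell contains a Cauchy hypersurface of the unexplored region. The Einstein equations then determine the rest.

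\subsection{Outline}
Section \ref{sec:forward} treats the constraints and the evolution problem. Section \ref{sec:go} constructs the beams and the exact solutions that they generate. Section \ref{sec:interaction} shows that the response map detects their collisions. The metric is recovered in Section \ref{sec:recovery}. The coefficient $\cA$ is analyzed in Appendix \ref{sec:app}.

\section{Preliminary results and the forward problem}\label{sec:forward}

\subsection{Notation and causal geometry}
We write $\la\cdot,\cdot\ra$ for the complex \emph{bilinear} pairing of tensors defined by $g$. We also put $\Box=\nabla^\alpha\nabla_\alpha$ and $Gw=w-\frac12(\tr w)g$.

We use the following standard facts \cite{ON}. The causal relation is closed and the chronological relation is open. The set $J^+(\Sigma)\cap J^-(K)$ is compact for compact $K$. A causal curve that is not a reparametrized null geodesic has chronologically related endpoints. We call this last fact the \emph{shortcut principle}.

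A \emph{ray} is an inextendible future directed null geodesic, up to reparametrization. It crosses $\Sigma$ exactly once, and we say that it \emph{starts} at that point. Two different rays meet in a discrete set, with nonparallel tangents.

By local uniqueness for \eqref{EVE}, there is an isometry $\iota$ between neighborhoods of $B$ in $M$ and in $\wt M$ that fixes $B$ and preserves the time orientation. If a ray $\gamma$ starts in $B$, its \emph{twin} $\wt\gamma$ is the ray of $\wt M$ that agrees with $\iota\circ\gamma$ near $B$. Since $\cR(0)=\wt\cR(0)$, the map
\[
\Theta=\wt\Phi\circ\Phi^{-1}:V\to\wt V
\]
is also an isometry.

We may decrease $\delta$. We do so until, in both spacetimes, the curves $\mu_z=\Phi(\cdot,z)$ are timelike and $\Phi(-\delta,z)\in I^-(\Sigma)$, and until
\begin{equation}\label{future}
\Theta(V\cap I^+(B))\subset I^+(\wt\Sigma),\qquad\Theta^{-1}(\wt V\cap I^+(B))\subset I^+(\Sigma).
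\end{equation}
To see that \eqref{future} can be arranged, note that only points near $p$ and $\wt p$ matter. If $p\in B$, then $\Theta=\iota$ there. Otherwise $J^+(\overline B)$ misses a neighborhood of these points.

\subsection{The constraint equations}
Let $\cC(a)$ be the value of the constraint map
\[
(h,k)\longmapsto\big(\operatorname{Scal}_h-|k|_h^2+(\tr_hk)^2-2\Lambda,\ \dv_hk-d\tr_hk\big)
\]
at $(h,k)+a$. It is a smooth map from a neighborhood of $0$ in $\mathcal X$ to $\mathcal Y=H_0^{m-1}(B)\times H_0^{m-1}(B)$. Let $\mathcal Y_Z$ be the subspace of elements supported in $Z$, and let $\Pi:\mathcal Y\to\mathcal Y/\mathcal Y_Z$ be the quotient map. Then $a$ is admissible exactly when $\Pi\cC(a)=0$.

The next lemma is a finite regularity form of the localized deformation theory of Corvino, Schoen, Chru\'sciel and Delay \cite{Co,CS,CD}.

\begin{lemma}\label{lem:constraints}
Under either hypothesis of Theorem \ref{thm:main}, the operator $\Pi D\cC(0)$ has a bounded right inverse $\mathcal S$.
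\end{lemma}

\begin{proof}
Write $\|\cdot\|_s$ for the norm of $H^s(B)$. We use the inequality of Ne\v{c}as, valid for every integer $s$ (see \cite{AG}):
\begin{equation}\label{necas}
\|u\|_s\le C(\|\nabla u\|_{s-1}+\|u\|_{s-1}).
\end{equation}
Take $s=1-m$. The adjoint $L=D\cC(0)^*$ maps pairs $(N,Y)\in H^s\times H^s$ to $H^{s-2}\times H^{s-1}$. Up to nonzero constant factors, its components are
\[
\nabla^2N-(\Delta_hN)h\quad\text{and}\quad\mathcal L_Yh-2(\dv_hY)h,
\]
plus terms of order at most one in the first component and of order zero in the second. The displayed expressions determine $\nabla^2N$ and $\mathcal L_Yh$ algebraically. Moreover, $\nabla^2Y$ is a combination of first derivatives of $\mathcal L_Yh$ and of $Y$ itself. Applying \eqref{necas} twice gives
\[
\|N\|_s+\|Y\|_s\le C\big(\|L(N,Y)\|_{H^{s-2}\times H^{s-1}}+\|N\|_{s-1}+\|Y\|_{s-1}\big).
\]
Hence $L$ has closed range and finite dimensional kernel. The elements of the kernel are smooth in $B$ by ellipticity, so they are KIDs.

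It follows that $\Pi D\cC(0)$ has closed range of finite codimension. A functional that annihilates this range is a KID that vanishes in the interior of $Z$. In case (i) it is zero. In case (ii) it is zero because a Killing field on a connected manifold cannot vanish on an open set without vanishing identically. So $\Pi D\cC(0)$ is a surjection of Hilbert spaces.
\end{proof}

\subsection{The evolution equations}\label{sec:gauge}
For a metric $g'$ close to $g$, set
\[
\Upsilon(g')_\lambda=g'_{\lambda\nu}g'^{\alpha\beta}(\Gamma'^{\,\nu}_{\alpha\beta}-\Gamma^\nu_{\alpha\beta}),\qquad
\cP(g')=-2(\Ric(g')-\Lambda g')+2\sym\nabla'\Upsilon(g').
\]
In terms of the connection $\nabla$ of $g$,
\begin{equation}\label{reduced}
\cP(g')=g'^{\alpha\beta}\nabla_\alpha\nabla_\beta g'+\mathsf N(g')(\nabla g',\nabla g')+\text{terms without derivatives of }g',
\end{equation}
where $\mathsf N(g')$ is a universal quadratic form. The contracted Bianchi identity gives
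\begin{equation}\label{bianchi}
\dv'G'\cP(g')=\Box'\Upsilon(g')+\Ric(g')\cdot\Upsilon(g').
\end{equation}
The linearization of $\Upsilon$ at $g$ is $\dv G$. The linearization of $\cP$ is $P=2\Lambda-\Delta_L$, where $\Delta_L$ is the Lichnerowicz operator. Thus $P$ equals $\Box$ plus a curvature term. It is formally symmetric, commutes with $G$, preserves trace-free tensors, and satisfies
\begin{equation}\label{divP}
\dv P=(\Box+\Lambda)\dv.
\end{equation}

We recall the standard existence theory \cite{CB,Ri}. There is a relatively compact open neighborhood $\cN$ of
\[
\big(J^-(\overline V)\cap J^+(\Sigma)\big)\cup\big(J^+(\overline V)\cap J^-(\Sigma)\big)
\]
whose closure lies in the domain of dependence of $\Sigma\setminus Z$, with the following properties. The energy estimates for $P$ hold in $\cN$ and in $\cN^+=\cN\cap J^+(\Sigma)$. The equation $\cP(g')=0$ has a unique solution in $\cN$ for Cauchy data close to those of $g$ in $H^{m+1}\times H^m$. If these data induce an admissible perturbation and $\Upsilon(g')=0$ on $\Sigma$, then $\Upsilon(g')=0$ in $\cN$, and $g'$ solves \eqref{EVE} there. Developments of the same perturbation are isometric, so $\cR$ is well defined.

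If the data depend smoothly on a parameter $\eps\in\C^3$, then $g'$ is jointly of class $C^{15}$ in $\eps$ and $x$. One sees this by treating $\eps$ as six more space variables in the associated symmetric hyperbolic system. This regularity is ample for what follows.

Finally, let $g^0$ be a metric close to $g$ near $\Sigma$, and let $a(g^0)$ be the perturbation of $(h,k)$ that it induces. For small $a$ there are unique Cauchy data
\[
\mathcal D(g^0,a)
\]
that have the lapse and shift of $g^0$, induce $(h,k)+a$, and satisfy $\Upsilon=0$ on $\Sigma$. Indeed, the last condition determines the normal derivatives of the lapse and shift algebraically. The difference between $\mathcal D(g^0,a)$ and the Cauchy data of $g^0$ is a smooth local expression that vanishes when $a-a(g^0)$ and $\Upsilon(g^0)|_\Sigma$ vanish.

\section{Geometric optics solutions}\label{sec:go}

Let $\rho\to\infty$. A family of tensors is \emph{tempered} if it is $O(\rho^N)$ for some $N$, and \emph{negligible} if it is $O(\rho^{-N})$ for every $N$. For the explicit smooth tensors below these bounds hold in every $C^k$ norm. For exact solutions they hold in Sobolev norms of order at least $m-2$, since each of three differentiations in $\eps$ costs one derivative. Beams are built along compact segments of rays, long enough that their ends play no role on $\overline\cN\cup\overline B$.

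\subsection{Gravitational beams}
A \emph{polarization} for a null covector $\zeta$ is a trace-free symmetric tensor $e$ with $e(\zeta^\sharp,\cdot)=0$.

\begin{prop}\label{prop:beam}
Let $y$ be a point of a ray $\gamma$. Let $\zeta\neq0$ be a real covector at $y$ with $\zeta^\sharp$ tangent to $\gamma$, and let $e$ be a polarization for $\zeta$. There is a trace-free symmetric tensor
\[
w=e^{i\rho\phi}A,\qquad A\sim\sum_{n\ge0}\rho^{-n}A_n,
\]
supported in an arbitrarily thin tube around $\gamma$, such that
\begin{equation}\label{phase}
\phi|_\gamma=0,\qquad d\phi(y)=\zeta,\qquad\operatorname{Im}\phi\ge c\operatorname{dist}(\cdot,\gamma)^2,\qquad A_0(y)=e,
\end{equation}
and such that $Pw$ and $\dv w$ are negligible. A beam of this kind that is given near one point of $\gamma$ extends along $\gamma$.
\end{prop}

\begin{proof}
Here $\operatorname{dist}$ refers to an auxiliary Riemannian metric. The standard construction \cite{Ra,FO} gives a phase $\phi$ as in \eqref{phase} such that $\la d\phi,d\phi\ra$ vanishes to infinite order on $\gamma$. Along $\gamma$, the covector $d\phi$ is real, null and tangent to $\gamma$.

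We now work with Taylor series along $\gamma$. The equation $Pw=0$ becomes
\[
i\mathcal TA_n+PA_{n-1}=0,\qquad\mathcal T=2\nabla_{\grad\phi}+\Box\phi,\qquad A_{-1}=0.
\]
These are linear ordinary differential equations for the Taylor coefficients. They have unique trace-free solutions with prescribed trace-free values on a hypersurface $H$ that crosses $\gamma$ transversally at $y$.

The amplitudes of $\dv w$ are $d_n=iA_n(\grad\phi,\cdot)+\dv A_{n-1}$. By \eqref{divP} they satisfy $i\mathcal Td_n+(\Box+\Lambda)d_{n-1}=0$. So they all vanish once they vanish on $H$.

For $\xi\ne0$, the map $A\mapsto A(\xi,\cdot)$ from trace-free symmetric tensors to covectors is onto. Indeed, its transpose is injective, because a symmetric product of two covectors has rank at most two and so cannot be a nonzero multiple of $g$. We can therefore choose $A_n|_H$ successively so that $d_n|_H=0$ and $A_0(y)=e$.

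Borel summation and a cutoff produce $w$. An amplitude that vanishes to infinite order on $\gamma$ contributes a negligible term, by \eqref{phase}. The same differential equations give the last assertion.
\end{proof}

In particular, a beam $w$ along a ray that starts in $B$ has a twin $\wt w$ along the twin ray, with $\wt w=\iota_*w$ near $B$.

\subsection{Interaction of two beams}
Let $\gamma_1,\gamma_2,\gamma_3$ be three different rays that start in $B$, and assume that
\begin{equation}\label{starts}
\gamma_1\text{ and }\gamma_2\text{ start at different points.}
\end{equation}
Let $w_j=e^{i\rho\phi_j}A^{(j)}$ be beams along them. We take the tubes so thin that they meet $\Sigma$ inside $B$, and that the first two are disjoint near $\Sigma$.

For $\eps\in\C^3$ write $\p_j=\p/\p\eps_j$ for the Wirtinger derivative. For $I\subset\{1,2,3\}$ let $\p_I$ be the product of the $\p_j$ with $j\in I$, evaluated at $\eps=0$. We consider the real metrics
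\begin{equation}\label{ansatz}
g^0_\eps=g+2\operatorname{Re}\Big(\sum_j\eps_jw_j+\sum_{j<l}\eps_j\eps_lw_{jl}\Big).
\end{equation}

\begin{lemma}\label{lem:second}
There are tensors $w_{jl}=e^{i\rho(\phi_j+\phi_l)}A^{(jl)}$, with $A^{(jl)}\sim\sum_{n\geq0}\rho^{-n}A_n^{(jl)}$ supported in arbitrarily small neighborhoods of $\gamma_j\cap\gamma_l$, such that $\p_I\cP(g^0_\eps)$ and $\p_I\Upsilon(g^0_\eps)$ are negligible for $|I|\le2$. For $I=\{1,2,3\}$ both vanish near $\Sigma$.
\end{lemma}

\begin{proof}
The case $|I|=1$ is Proposition \ref{prop:beam}. For $I=\{j,l\}$ we must solve
\begin{equation}\label{second}
Pw_{jl}=-D^2\cP(g)(w_j,w_l)
\end{equation}
up to a negligible error. The right side is $\rho^2e^{i\rho(\phi_j+\phi_l)}$ times a classical amplitude. It is negligible away from the finitely many points of $\gamma_j\cap\gamma_l$.

At each of these points $d\phi_j$ and $d\phi_l$ are real, null and not parallel. Hence $\la d\phi_j+d\phi_l,d\phi_j+d\phi_l\ra\neq0$ nearby. The amplitudes $A_n^{(jl)}$ are found successively by dividing by this function. We then cut them off near the intersection points.

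Now apply $\p_{\{j,l\}}$ to \eqref{bianchi}. We find that $(\Box+\Lambda)\p_{\{j,l\}}\Upsilon(g^0_\eps)$ vanishes as a formal series in $\rho^{-1}$ at each intersection point. Its phase is again $\phi_j+\phi_l$, which is not characteristic. So all amplitudes of $\p_{\{j,l\}}\Upsilon(g^0_\eps)$ vanish to infinite order at these points, and this tensor is negligible.

Every term with $|I|=3$ is supported in the intersection of the three tubes, which is disjoint from a neighborhood of $\Sigma$.
\end{proof}

The construction is local. We may therefore define $\wt g^0_\eps$ from the twin beams in such a way that $\wt g^0_\eps=\iota_*g^0_\eps$ near $B$. The source of the third order interaction is
\begin{equation}\label{F}
F=\p_{\{1,2,3\}}\cP(g_\eps^0)=D^3\cP(g)(w_1,w_2,w_3)+\sum D^2\cP(g)(w_n,w_{jl}).
\end{equation}
The sum runs over the three splittings $\{1,2,3\}=\{n\}\cup\{j,l\}$.

\subsection{Exact vacuum solutions}

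\begin{prop}\label{prop:exact}
For each large $\rho$ there is a smooth family of admissible perturbations $a_\eps$, defined for small $\eps$, with $a_0=0$ and the following properties. It has developments $g_\eps$ in $\cN$ with $g_0=g$ and $\Upsilon(g_\eps)=0$. The tensors $u_I=\p_Ig_\eps$ are tempered in $\cN$, and:
\begin{enumerate}
\item[(a)] $u_j-w_j$ and $u_{jl}-w_{jl}$ are negligible in $\cN^+$;
\item[(b)] the Cauchy data of $u_{123}$ are negligible, and $Pu_{123}+F$ is negligible in $\cN^+$.
\end{enumerate}
The same family $a_\eps$ has developments $\wt g_\eps$ in $\wt\cN$ with the corresponding properties.
\end{prop}

\begin{proof}
Put $a^0_\eps=a(g^0_\eps)\in\mathcal X$. By the Gauss and Codazzi equations, $\cC(a^0_\eps)$ is a combination of components of $\Ric(g^0_\eps)-\Lambda g^0_\eps$ on $\Sigma$. Lemma \ref{lem:second} shows that $\p_I\cC(a^0_\eps)$ is negligible for every $I$.

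By Lemma \ref{lem:constraints} and the implicit function theorem, the equation
\[
\Pi\cC(a^0_\eps+\mathcal S\sigma_\eps)=0
\]
has a smooth solution $\sigma_\eps$ with $\sigma_0=0$. Differentiating it gives
\[
\p_I\sigma_\eps=-\Pi\p_I\cC(a^0_\eps)+\cdots.
\]
Each omitted term is a fixed bounded multilinear expression in tempered arguments, at least one of which is $\p_J\sigma_\eps$ with $\emptyset\ne J\subsetneq I$. By induction, every $\p_I\sigma_\eps$ is negligible. We set $a_\eps=a^0_\eps+\mathcal S\sigma_\eps$.

Let $g_\eps$ solve $\cP(g_\eps)=0$ with Cauchy data $\mathcal D(g^0_\eps,a_\eps)$. By Section \ref{sec:gauge}, it is a vacuum development of $a_\eps$ with $\Upsilon(g_\eps)=0$. All the derivatives $\p_I(a_\eps-a^0_\eps)$ and $\p_I\Upsilon(g^0_\eps)|_\Sigma$ are negligible. Hence $u_I$ and $\p_Ig^0_\eps$ have the same Cauchy data up to negligible terms.

The equation $\p_I\cP(g_\eps)=0$ expresses $Pu_I$ as a polynomial in the $u_J$, $J\subsetneq I$, and their first two derivatives. The energy estimates show inductively that each $u_I$ is tempered. Subtracting $\p_I\cP(g^0_\eps)$ and using Lemma \ref{lem:second}, they give (a), and then (b).

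Since $a(\wt g^0_\eps)=a^0_\eps$, the same argument applies in $\wt M$.
\end{proof}

\section{Detection of three-wave interactions}\label{sec:interaction}

From now on we assume $\cR=\wt\cR$. We keep the rays and beams of Section \ref{sec:go}. Let $x_0\in V\cap I^+(B)$, and let $\gamma_0$ be a ray through $x_0$. Let $\wt\gamma_0$ be the ray of $\wt M$ that agrees with $\Theta\circ\gamma_0$ near $\wt x_0=\Theta(x_0)$. We assume that
\begin{equation}\label{distinct}
\gamma_0\neq\gamma_j\quad\text{and}\quad\wt\gamma_0\ne\wt\gamma_j,\qquad j=1,2,3.
\end{equation}

\subsection{An integral identity}
By \eqref{distinct} we can choose a short closed segment $\ell\subset\gamma_0$, before $x_0$ and as close to it as we like, and a small neighborhood $U\subset V\cap I^+(B)$ of $\ell$, such that $\overline U$ misses $\gamma_1,\gamma_2,\gamma_3$ and $\Theta(\overline U)$ misses their twins. By \eqref{future}, $\Theta(U)\subset I^+(\wt\Sigma)$. Proposition \ref{prop:exact}(a) then gives
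\begin{equation}\label{quiet}
u_I\text{ is negligible in }U\text{ and }\wt u_I\text{ is negligible in }\Theta(U),\qquad1\le|I|\le2.
\end{equation}

Let $w_0$ be a beam along $\gamma_0$ in a thin tube. Let $\wt w_0$ be the continuation of $\Theta_*(w_0|_U)$ along $\wt\gamma_0$. Choose a smooth function $\chi$ on the tube that equals $1$ before $\ell$, equals $0$ after $\ell$, and has $d\chi$ supported in $U$. Define $\wt\chi$ likewise, with $\wt\chi\circ\Theta=\chi$ in $U$.

\begin{prop}\label{prop:identity}
We have
\begin{equation}\label{identity}
\int_{\cN^+}\la F,\chi w_0\ra\,dV_g=\int_{\wt\cN^+}\la\wt F,\wt\chi\wt w_0\ra\,dV_{\wt g}+O(\rho^{-\infty}).
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: Green's formula.}
Consider the linearized Einstein operator
\[
\cE v=G(Pv-2\sym\nabla\dv Gv).
\]
It satisfies $\dv\cE v=0$ for all $v$, by the Bianchi identity. Take $v=\chi w_0$, so that $Gv=v$. Both $\cE v$ and $\dv v$ are negligible outside any fixed neighborhood of $\ell$.

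The boundary terms on $\Sigma$ are negligible by Proposition \ref{prop:exact}(b). So integration by parts gives
\[
\int_{\cN^+}\la u_{123},\cE v\ra\,dV_g=\int_{\cN^+}\big(\la Pu_{123},v\ra+2\la\dv Gu_{123},\dv v\ra\big)\,dV_g+O(\rho^{-\infty}).
\]
The equation $\p_{\{1,2,3\}}\Upsilon(g_\eps)=0$ and \eqref{quiet} show that $\dv Gu_{123}$ is negligible in $U$. Choose $\kappa\in C_0^\infty(U)$ equal to $1$ near $\ell$. We obtain
\begin{equation}\label{green}
\int_U\kappa\la u_{123},\cE v\ra\,dV_g=-\int_{\cN^+}\la F,v\ra\,dV_g+O(\rho^{-\infty}).
\end{equation}
The same formula holds in $\wt M$.

\textbf{Step 2: Removal of the gauge.}
Identify $V$ with $\wt V$ through $\Theta$. Let $\Phi_\eps$ and $\wt\Phi_\eps$ be the Fermi maps of $g_\eps$ and $\wt g_\eps$, and put $\psi_\eps=\wt\Phi_\eps\circ\Phi_\eps^{-1}$. Since $\cR(a_\eps)=\wt\cR(a_\eps)$, we have near $\overline U$
\[
g_\eps=\psi_\eps^*\wt g_\eps,\qquad\psi_0=\operatorname{id}.
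\]
The derivatives $\p_I\psi_\eps$ are tempered. This follows by differentiating the equations of geodesics and of parallel transport, because the $u_I$ and $\wt u_I$ are tempered.

With $Y_\eps=(d\psi_\eps)^{-1}\p_3\psi_\eps$, we have
\[
\p_3g_\eps=\psi_\eps^*(\p_3\wt g_\eps)+\mathcal L_{Y_\eps}g_\eps.
\]
Apply $\p_{\{1,2\}}$ and put $X=\p_{\{1,2\}}Y_\eps$. Apart from $u_{123}$, $\wt u_{123}$ and $\mathcal L_Xg$, every resulting term is a differential operator with tempered coefficients applied to some $u_I$ or $\wt u_I$ with $1\le|I|\le2$. By \eqref{quiet},
\[
u_{123}-\wt u_{123}=\mathcal L_Xg+O(\rho^{-\infty})\quad\text{in }U.
\]
Since $X$ is tempered and $\cE v$ is negligible on the support of $d\kappa$,
\[
\int_U\kappa\la\mathcal L_Xg,\cE v\ra\,dV_g=\int_U\la\mathcal L_{\kappa X}g,\cE v\ra\,dV_g+O(\rho^{-\infty}).
\]
The last integral is zero because $\dv\cE v=0$. So the left sides of \eqref{green} for the two spacetimes differ by a negligible amount.
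\end{proof}

\subsection{The interaction coefficient}
Take for a moment the Minkowski metric $\eta$ as background, with $\Lambda=0$. For arbitrary covectors $\zeta_j$ and symmetric tensors $e_j$, insert $\eta+\sum\eps_je_je^{i\zeta_j\cdot x}$ into $\cP$. Write the coefficients of $\eps_1\eps_2$ and of $\eps_1\eps_2\eps_3$ as
\[
\mathsf Q(\zeta_1,e_1;\zeta_2,e_2)\,e^{i(\zeta_1+\zeta_2)\cdot x},\qquad
\mathsf T(\zeta_1,e_1;\zeta_2,e_2;\zeta_3,e_3)\,e^{i(\zeta_1+\zeta_2+\zeta_3)\cdot x}.
\]
The tensors $\mathsf Q$ and $\mathsf T$ are polynomials, homogeneous of degree two in the covectors. They are symmetric in the pairs $(\zeta_j,e_j)$ and equivariant under the Lorentz group.

Now let $\zeta_0,\dots,\zeta_3$ be pairwise nonparallel real null covectors with polarizations $e_0,\dots,e_3$. Put $\zeta_{jl}=\zeta_j+\zeta_l$ and
\begin{equation}\label{A}
e_{jl}=\frac{\mathsf Q(\zeta_j,e_j;\zeta_l,e_l)}{\la\zeta_{jl},\zeta_{jl}\ra},\qquad
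\cA=\Big\la e_0,\ \mathsf T(\zeta_1,e_1;\zeta_2,e_2;\zeta_3,e_3)+\sum\mathsf Q(\zeta_n,e_n;\zeta_{jl},e_{jl})\Big\ra,
\end{equation}
with the same sum as in \eqref{F}. The following lemma is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:A}
There is $c_0>0$ with the following property. If $\zeta_0,\dots,\zeta_3$ are pairwise nonparallel real null covectors and
\begin{equation}\label{resonance}
\zeta_0+\zeta_1+\zeta_2+\zeta_3=0,\qquad|\la\zeta_1,\zeta_3\ra|\le c_0|\la\zeta_1,\zeta_2\ra|,
\end{equation}
then $\cA\ne0$ for some choice of polarizations.
\end{lemma}

\begin{prop}\label{prop:detect}
Assume \eqref{starts} and \eqref{distinct}. Suppose that $\gamma_0,\dots,\gamma_3$ have exactly one common point $y$ in $J^+(\Sigma)\cap J^-(x_0)$, and that $y\ne x_0$. Suppose also that there are nonzero covectors $\zeta_j$ at $y$, with $\zeta_j^\sharp$ tangent to $\gamma_j$, that satisfy \eqref{resonance}. Then $\wt\gamma_0,\dots,\wt\gamma_3$ have a common point in $J^+(\wt\Sigma)\cap J^-(\wt x_0)$.
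\end{prop}

\begin{proof}
Choose the polarizations by Lemma \ref{lem:A}, the beams by Proposition \ref{prop:beam}, and $\ell$ after $y$. By \eqref{starts}, $y\notin\Sigma$.

Put $\Xi=\phi_0+\phi_1+\phi_2+\phi_3$. By \eqref{reduced} and \eqref{F}, the integrand on the left of \eqref{identity} has the form
\[
\rho^2e^{i\rho\Xi}\big(b(x)+O(\rho^{-1})\big).
\]
The leading term comes from letting both derivatives in \eqref{reduced} fall on the exponentials. The same rule in \eqref{second} gives $A_0^{(jl)}(y)=e_{jl}$. Hence $b(y)=\cA$.

Outside any neighborhood of $y$, the function $\operatorname{Im}\Xi$ is bounded below by a positive constant on the support of the integrand. Near $y$, \eqref{phase} and \eqref{resonance} give
\[
\Xi(y)=0,\qquad d\Xi(y)=0,\qquad\operatorname{Im}\Xi\ge c\operatorname{dist}(\cdot,y)^2.
\]
In normal coordinates at $y$, substitute $x=\rho^{-1/2}x'$. By dominated convergence the left side of \eqref{identity} tends to
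\[
\cA\int_{\mathbb R^4}e^{\frac i2\Xi''(y)x'\cdot x'}\,dx'\neq0.
\]
If the four rays in $\wt M$ had no common point in the stated set, the imaginary part of the total phase would be bounded below on the support of the other integrand. The right side of \eqref{identity} would then tend to zero.
\end{proof}

\section{Recovery of the metric}\label{sec:recovery}

\subsection{Observation times}
We use the earliest observation functions of \cite{KLU}. For $y\in J^+(\Sigma)$ and $|z|<\delta$, let
\[
f(y,z)=\inf\big(\{t\in(-\delta,T):\Phi(t,z)\in J^+(y)\}\cup\{T\}\big).
\]
This function is continuous and larger than $-\delta$. We have $y\in I^-(q)$ if and only if $f(y,0)<T$. A point $\Phi(t,z)\in V$ lies in $J^+(y)\setminus I^+(y)$ if and only if $t=f(y,z)$. Note also that a given ray meets $\mu_z$ only for $z$ in a set of measure zero.

\begin{lemma}\label{lem:inj}
Let $y,y'\in J^+(\Sigma)\cap I^-(q)$. If $f(y,z)=f(y',z)$ for all small $z$, then $y=y'$.
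\end{lemma}

\begin{proof}
Choose a small $z$ such that $\mu_z$ contains neither point, and put $x_0=\Phi(f(y,z),z)$. A ray $\gamma$ joins $y$ to $x_0$. A point $x\in\gamma$ slightly before $x_0$ lies in $J^+(y)\setminus I^+(y)$, and hence in $J^+(y')$. Since $x_0\notin I^+(y')$, the shortcut principle shows that $y'\in\gamma$.

Suppose that $y\neq y'$, say $y$ precedes $y'$. Choose a small $z'$ such that $\mu_{z'}$ misses $\gamma$. The causal path from $y$ through $y'$ to $\Phi(f(y',z'),z')$ is not a null geodesic. So $f(y,z')<f(y',z')$, a contradiction.
\end{proof}

If two rays start at different points of $B$ and meet in $J^+(\Sigma)$, they have a \emph{first intersection} there. Arguments based on first intersections also appear in \cite{KLU,FLO}. In the next statement we read $f(y,\cdot)$ as the constant $T$ when the rays do not meet in $J^+(\Sigma)$.

\begin{prop}\label{prop:first}
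Let $\gamma_1,\gamma_2$ start at different points of $B$. Let $y$ be their first intersection, and let $\wt y$ be that of their twins. Then $f(y,\cdot)=\wt f(\wt y,\cdot)$.
\end{prop}

\begin{proof}
By symmetry and continuity, it suffices to prove $\wt f(\wt y,z)\le f(y,z)$ when $f(y,z)<T$, the curve $\mu_z$ misses $\gamma_1$ and $\gamma_2$, and $\wt\mu_z$ misses their twins. Put $x_0=\Phi(f(y,z),z)$. Then $x_0\ne y$, $x_0\in I^+(B)$ and $x_0\notin I^+(y)$. Let $\gamma_0$ be a ray from $y$ to $x_0$. Condition \eqref{distinct} holds for $j=1,2$.

Let $\xi_0,\xi_1,\xi_2$ be the tangents of these rays at $y$. Three pairwise nonparallel null vectors are linearly independent, and the null directions in their span form a circle. Choose $\xi_3$ in this circle, close to $\xi_1$ but not parallel to it. The ray $\gamma_3$ through $(y,\xi_3)$ then starts in $B$. After excluding at most one direction, we have $\wt\gamma_3\ne\wt\gamma_0$.

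The four vectors satisfy a linear relation $\sum\kappa_j\xi_j=0$, and all $\kappa_j$ are nonzero. Put $\zeta_j=\kappa_j\xi_j^\flat$. Since the $\zeta_j$ are null and sum to zero, $\la\zeta_1,\zeta_3\ra=\la\zeta_0,\zeta_2\ra$ and $\la\zeta_1,\zeta_2\ra=\la\zeta_0,\zeta_3\ra$. Therefore
\[
\frac{\la\zeta_1,\zeta_3\ra^2}{\la\zeta_1,\zeta_2\ra^2}=\frac{\la\xi_1,\xi_3\ra\la\xi_0,\xi_2\ra}{\la\xi_1,\xi_2\ra\la\xi_0,\xi_3\ra}\longrightarrow0\qquad\text{as }\xi_3\to\xi_1.
\]
So \eqref{resonance} holds if $\xi_3$ is close enough to $\xi_1$.

Any other common point $y'$ of the four rays in $J^+(\Sigma)\cap J^-(x_0)$ would come after $y$. Following $\gamma_1$ from $y$ to $y'$ and then $\gamma_0$ to $x_0$ would give $x_0\in I^+(y)$. So there is no such point, and Proposition \ref{prop:detect} applies. It shows that $\wt\gamma_1$ and $\wt\gamma_2$ meet in $J^+(\wt\Sigma)\cap J^-(\wt x_0)$. Hence $\wt y$ exists and lies in $J^-(\wt x_0)$.
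\end{proof}

Let $W\subset I^-(q)$ be the set of all first intersections that lie in $I^-(q)$. Proposition \ref{prop:first} and Lemma \ref{lem:inj} give a bijection
\[
\Psi:W\to\wt W,\qquad\wt f(\Psi(y),\cdot)=f(y,\cdot).
\]
It is a homeomorphism. Indeed, if $y_n\to y$ in $W$, then the points $\Psi(y_n)$ lie in the compact set $J^+(\wt\Sigma)\cap J^-(\wt q)$. Every limit point has observation function $f(y,\cdot)$, and so equals $\Psi(y)$.

A point $y\in I^+(\Sigma)$ close enough to a point of $B$ is the first intersection of any two rays through it. The first intersection of their twins is $\iota(y)$. Thus $f(y,\cdot)=\wt f(\iota(y),\cdot)$ for such $y$. It follows that
\begin{equation}\label{nearB}
B\cap I^-(q)=B\cap I^-(\wt q),\qquad\Psi=\iota\ \text{ just to the future of this set.}
\end{equation}

\subsection{Recovery of the metric in a shell}
Fix $x\in B\cap I^-(q)$. Take coordinates on $\Sigma$ centered at $x$, and a coordinate ball $B_R$ with closure in $B\cap I^-(q)$. For $y\in J^+(\Sigma)$ define
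\[
r(y)=\min\big(\{|x'|:x'\in\overline{B_R}\cap J^-(y)\}\cup\{R\}\big).
\]
This function does not increase along future directed causal curves. It is continuous, because the causal relation is closed and $J^-(y)\cap\Sigma$ is the closure of $I^-(y)\cap\Sigma$ for $y\in I^+(\Sigma)$. Consider the open sets
\[
D=I^+(B_R)\cap I^-(q),\qquad S=\{y\in D:r(y)>0\}.
\]
We call $S$ the \emph{shell}. Note that $D$ consists of the points of $I^+(\Sigma)\cap I^-(q)$ where $r<R$.

\begin{prop}\label{prop:shell}
We have $S\subset W$, and $\Psi$ is a smooth isometry of $S$ onto $\wt S$ that preserves the time orientation.
\end{prop}

\begin{proof}
\textbf{Step 1: Rays through a point of the shell.}
Let $y\in S$ and $s=r(y)$. There is $x_1\in\p B_s\cap J^-(y)$, while $y\notin I^+(\overline{B_s})$. Any causal curve from $x_1$ to $y$ is therefore a null geodesic normal to $\p B_s$ \cite[Chapter 10]{ON}. It points outward, since the inward normal ray enters $I^+(B_s)$ at once. So there is exactly one such curve. We call its ray $\gamma_1$ a \emph{generator} for $y$. Between $x_1$ and $y$ we have $r=s$ on $\gamma_1$, and this part of $\gamma_1$ lies in $S$, except for $x_1$.

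Let $\gamma\ne\gamma_1$ be another ray through $y$ that starts in $B$. All rays through $y$ close to $\gamma_1$ start in $B$. By the uniqueness just proved, $\gamma$ does not start at $x_1$. By the shortcut principle, it does not meet $\gamma_1$ between $x_1$ and $y$. So $y$ is the first intersection of $\gamma_1$ and $\gamma$. Hence $y\in W$, and
\begin{equation}\label{twins}
\text{the twin of every ray from $B$ through $y$ passes through }\Psi(y).
\end{equation}

\textbf{Step 2: The shells correspond.}
Applying \eqref{twins} to $\gamma_1$ gives $\wt r(\Psi(y))\le r(y)$. The analogous inequality holds for $\Psi^{-1}$ on $\wt S$.

Along $\gamma_1$ the function $\wt r\circ\Psi$ is continuous, and it tends to $s$ at $x_1$ by \eqref{nearB}. If it were less than $s$ at $y$, it would take a value in $(0,s)$ at some point $y'$ between $x_1$ and $y$. Then $\Psi(y')\in\wt S$, and so
\[
s=r(y')\le\wt r(\Psi(y'))<s,
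\]
which is impossible. Thus $\wt r\circ\Psi=r$ on $S$. By symmetry $\Psi(S)=\wt S$.

\textbf{Step 3: Smoothness and conformality.}
Near $y$ choose two nonparallel smooth null vector fields whose rays start in $B$. For $y'$ near $y$, the twins of the two rays through $y'$ depend smoothly on $y'$. By \eqref{twins} they meet at $\Psi(y')$, and their tangents there are independent.

Choose two coordinate functions near $\Psi(y)$ whose differentials are independent on the span of these tangents. Equating these coordinates on the two twins gives two equations for the two curve parameters, with invertible Jacobian. Since $\Psi$ is continuous, the implicit function theorem shows that it is smooth. So is $\Psi^{-1}$.

By \eqref{twins}, $d\Psi_y$ maps an open subset of the null cone into the null cone. A quadratic form that vanishes on an open subset of the null cone is a multiple of $g$. Comparing signatures, we get $\Psi^*\wt g=\Omega^{-2}g$ with $\Omega>0$ smooth.

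\textbf{Step 4: The conformal factor.}
We argue as in \cite{KLU}. The tensor
\[
\Ric(\Omega^{-2}g)-\Ric(g)-2\Omega^{-1}\nabla^2\Omega
\]
is pointwise a multiple of $g$. Both metrics are Einstein, so $\nabla^2\Omega(\xi,\xi)=0$ for null $\xi$. Thus $\Omega$ is an affine function of the affine parameter along $\gamma_1$. It equals $1$ near $x_1$ by \eqref{nearB}, and hence $\Omega(y)=1$. The time orientation is preserved near $x_1$, and therefore at $y$.
\end{proof}

\subsection{Recovery of the metric behind the shell}
We use two classical results. A globally hyperbolic spacetime has a smooth spacelike Cauchy hypersurface \cite{BS}. All globally hyperbolic developments of given smooth vacuum data embed isometrically in one maximal globally hyperbolic development, compatibly with the data \cite{CBG,Ri}.

\begin{prop}\label{prop:fill}
There is an isometry $\Psi_x:D\to\wt D$ that agrees with $\Theta$ near $\mu\cap D$. For each $y\in D$ it satisfies $\wt f(\Psi_x(y),z)=f(y,z)$ for all small $z$.
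\end{prop}

\begin{proof}
\textbf{Step 1: A common Cauchy hypersurface.}
Choose $x'\in I^+(x)$ close to $x$, and put
\[
O=S\cup\big(I^+(\Sigma)\cap I^-(x')\big)\subset D.
\]
Define $\wt O$ in the same way, using $\iota(x')$. By \eqref{nearB} and Proposition \ref{prop:shell}, $\Psi$ is an isometry of $O$ onto $\wt O$.

The set $D$ is connected and causally convex. The open set $O$ is a past set in $D$, because $r$ does not decrease toward the past. So both are globally hyperbolic.

Every inextendible timelike curve in $D$ begins in $O$. To see this, note that it has a past endpoint $y\in J^+(\Sigma)\cap I^-(q)$ outside $D$. If $r(y)>0$, the curve begins in $S$. If $r(y)=0$, then $y\in\Sigma$, so $y=x$, and the curve begins in $I^-(x')$.

Let $C$ be a smooth spacelike Cauchy hypersurface of $O$. An inextendible timelike curve in $D$ meets $O$ in a nonempty initial segment, which is inextendible in $O$. So it meets $C$ exactly once, and $C$ is a Cauchy hypersurface of $D$. In particular $C$ and $O$ are connected. For the same reason $\Psi(C)$ is a Cauchy hypersurface of $\wt D$.

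Thus $D$ and $\wt D$ are developments of the same vacuum data. Let $j:D\to\widehat D$ and $\wt\jmath:\wt D\to\widehat D$ be their embeddings in the maximal development. The isometric maps $j$ and $\wt\jmath\circ\Psi$ agree to first order on $C$, and hence they agree on $O$.

\textbf{Step 2: The observers correspond.}
Since $x\in I^-(q)$, the set $\mu\cap D$ is a nonempty inextendible timelike curve in $D$. Choose $t_0\in(0,T)$ with $\mu(t_0)\in O$.

By strong causality, causal curves between points near $\mu(t_0)$ stay in $V$, and the same holds in $\wt M$. Hence $f(y,z)=\wt f(\Theta(y),z)$ for $y$ near $\mu(t_0)$ and small $z$. Lemma \ref{lem:inj} gives $\Psi=\Theta$ near $\mu(t_0)$. The geodesics $j\circ\mu$ and $\wt\jmath\circ\wt\mu$ therefore agree near $t_0$, and so on $[t_0,T)$.

\textbf{Step 3: The images coincide.}
Let $y\in D$. If $y\in O$, then $j(y)\in\wt\jmath(\wt D)$. Otherwise $y$ lies to the future of $C$. For $t$ close to $T$ there is then a past directed timelike curve in $D$ from $\mu(t)$ through $y$ to $C$.

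Its image under $j$ begins at $\wt\jmath(\wt\mu(t))$. This image cannot leave $\wt\jmath(\wt D)$ before it reaches $j(C)$, because $\Psi(C)$ is a Cauchy hypersurface of $\wt D$ and $j(C)$ is achronal in $\widehat D$. So again $j(y)\in\wt\jmath(\wt D)$. By symmetry $j(D)=\wt\jmath(\wt D)$, and we set $\Psi_x=\wt\jmath^{\,-1}\circ j$.

The isometries $\Psi_x$ and $\Theta$ agree near $\mu(t_0)$. Hence they agree on the component of $V\cap D$ that contains $\mu\cap D$. For $y\in D$ and small $z$, the point $\Phi(f(y,z),z)$ lies in this component. A causal curve from $y$ to that point lies in $D$, and its image under $\Psi_x$ shows that $\wt f(\Psi_x(y),z)\le f(y,z)$. The reverse inequality follows by symmetry.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
As $x$ ranges over $B\cap I^-(q)=B\cap I^-(\wt q)$, the sets $D$ cover $I^+(B)\cap I^-(q)$ and the sets $\wt D$ cover $I^+(B)\cap I^-(\wt q)$. By Proposition \ref{prop:fill} and Lemma \ref{lem:inj}, the maps $\Psi_x$ agree on overlaps, and so do their inverses. Together they define the required isometry. \qed

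\appendix
\section{Nonvanishing of the interaction coefficient}\label{sec:app}

The quantity $\cA$ is a form of the tree level scattering amplitude of four gravitons, which was computed by DeWitt \cite{DeW}. We need only its pole in the forward direction, and we derive that directly. The tensor in \eqref{isaacson} below is, up to a constant factor, Isaacson's effective stress-energy tensor \cite{Is}.

\begin{proof}[Proof of Lemma \ref{lem:A}]
\textbf{Step 1: A normal form.}
Put $\sigma=\la\zeta_1,\zeta_2\ra$ and $\tau=\la\zeta_1,\zeta_3\ra$. Since $\zeta_0$ is null, $\la\zeta_2,\zeta_3\ra=-\sigma-\tau$. For small $c_0$ this has the sign opposite to that of $\sigma$.

The coefficient $\cA$ is symmetric in the indices $1$ and $3$, and it is homogeneous in the covectors. So we may assume that $\sigma=-2$ and $|\tau|\le4c_0$. The covectors $\zeta_1,\zeta_2,\zeta_3$ span a Lorentzian three dimensional space. Their Gram determinant $-2\sigma\tau(\sigma+\tau)$ is therefore negative, which means that $\tau>0$. Write $\tau=1-\cos\theta$ with $\theta>0$ small.

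Linearly independent triples with the same Gram matrix differ by a Lorentz transformation. With $\nu_\theta=\cos\theta\,dx^1+\sin\theta\,dx^2$, we may thus assume that
\[
\zeta_1=dx^0+dx^1,\quad\zeta_2=dx^0-dx^1,\quad\zeta_3=-dx^0-\nu_\theta,\quad\zeta_0=-dx^0+\nu_\theta.
\]
Let $\nu_\theta^\perp=-\sin\theta\,dx^1+\cos\theta\,dx^2$, and choose the polarizations
\[
e_1=e_2=e:=dx^2\otimes dx^2-dx^3\otimes dx^3,\qquad e_0=e_3=\nu_\theta^\perp\otimes\nu_\theta^\perp-dx^3\otimes dx^3.
\]
As $\theta\to0$, the numbers $\la\zeta_{12},\zeta_{12}\ra$ and $\la\zeta_{23},\zeta_{23}\ra$ tend to $-4$ and $4$. On the other hand, $\zeta_{13}\to0$ and $\la\zeta_{13},\zeta_{13}\ra=2\tau$. Only the term containing $e_{13}$ in \eqref{A} can be unbounded, and
\begin{equation}\label{limit}
\lim_{\theta\to0}2\tau\cA=\big\la e,\mathsf Q(\zeta_2,e;0,b)\big\ra,\qquad b=\mathsf Q(\zeta_1,e;-\zeta_1,e).
\end{equation}

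\textbf{Step 2: The residue.}
Put $u=x^0+x^1$ and consider the plane wave metric $g'=\eta+\varphi(u)e$. Its Ricci tensor and gauge covector are
\begin{align*}
\Ric(g')&=-\sum_\pm\frac{(\sqrt{1\pm\varphi})''}{\sqrt{1\pm\varphi}}\,du\otimes du=\Big(\varphi\varphi''+\frac12(\varphi')^2+\cdots\Big)du\otimes du,\\
\Upsilon(g')&=-\frac12\,d\log(1-\varphi^2)=\frac12\,d(\varphi^2)+\cdots,
\end{align*}
where the dots denote terms of degree at least four in $\varphi$.

Take $\varphi=\eps_1e^{iu}+\eps_3e^{-iu}$. The coefficient of $\eps_1\eps_3$ in $\varphi^2$ is constant, so the gauge term does not contribute. The coefficient of $\eps_1\eps_3$ in $\varphi\varphi''+\frac12(\varphi')^2$ is $-2+1=-1$. Since $\cP=-2\Ric+2\sym\nabla'\Upsilon$, we find
\begin{equation}\label{isaacson}
b=2\,\zeta_1\otimes\zeta_1.
\end{equation}

For a constant tensor $b$, only the first term of \eqref{reduced} contributes to $\mathsf Q(\zeta_2,e;0,b)$. It gives
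\[
\mathsf Q(\zeta_2,e;0,b)=b(\zeta_2^\sharp,\zeta_2^\sharp)\,e=2\sigma^2e=8e.
\]
As $\la e,e\ra=2$, the limit in \eqref{limit} is $16$. Hence $\cA\ne0$ for all small $\theta>0$.
\end{proof}

\end{document}
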